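\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\tD}{\widetilde D}
\newcommand{\tR}{\widetilde R}
\DeclareMathOperator{\sn}{sn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Pinched contact metric manifolds:\\ a sphere theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We extend the contact sphere theorem of Etnyre, Komendarczyk and Massot beyond dimension three. We prove that if a contact manifold of dimension at least five has a complete compatible metric whose sectional curvature is pointwise $0.95$-pinched, then its universal cover is contactomorphic to the standard contact sphere. With a larger pinching constant, again independent of the dimension, the manifold itself is contactomorphic to a quotient of the standard sphere by a finite unitary group. The proof rests on pointwise bounds for the Nijenhuis tensor of the almost K\"ahler cone.
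\end{abstract}

\section{Introduction}
A \emph{contact metric manifold} $(M,\alpha,g)$ is a manifold of dimension $2n+1$ with a contact form $\alpha$ and a Riemannian metric $g$ such that, in suitable local orthonormal coframes,
\[\alpha=e^{2n+1},\qquad d\alpha=2(e^1\wedge e^2+\dots+e^{2n-1}\wedge e^{2n}).\]
The metric is then called \emph{compatible} with the contact structure $\ker\alpha$. Every contact form has compatible metrics. The basic example is the unit sphere $S^{2n+1}\subset\C^{n+1}$, whose complex tangent hyperplanes form the \emph{standard} contact structure.

A metric of positive sectional curvature is \emph{pointwise $\delta$-pinched} if the ratio of any two sectional curvatures at the same point is at least $\delta$. It is \emph{$\delta$-pinched} if the same holds for curvatures at any two points. Both conditions are invariant under homothety, so the factor $2$ in the definition above is only a normalization.

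The sphere theorems of Riemannian geometry recover the manifold from a pinching condition (see \cite{Klingenberg,Ruh,BS}). Etnyre, Komendarczyk and Massot discovered that in dimension three the contact structure can be recovered as well: if a closed contact $3$-manifold has a compatible metric which is $\delta$-pinched with $\delta>4/9$, then its universal cover is the standard contact sphere \cite{EKM}. Ge and Huang lowered the constant to $1/4$ \cite{GeHuang}. Both proofs show that the contact structure is tight, and conclude with Eliashberg's theorem that $S^3$ has only one tight contact structure \cite{Eliashberg}.

The last step has no analogue in higher dimensions. For instance, each sphere $S^{4k+1}$, $k\geq1$, carries infinitely many distinct Stein fillable contact structures \cite{Ustilovsky}. For compatible metrics in arbitrary dimension, lower bounds on the size of Darboux balls are given in \cite{EKM2}. Global uniqueness is known in two rigid situations. By a theorem of Olszak, a contact metric manifold of constant curvature and dimension at least five is Sasakian, with curvature $1$ \cite{Olszak}. By a theorem of He and Sun, a compact, simply connected Sasakian manifold of positive curvature is a weighted sphere \cite{HeSun}. To our knowledge, the following question has remained open in every dimension $2n+1\geq5$:

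\medskip
{\em Is there a $\delta<1$ such that every compact, simply connected, $\delta$-pinched contact metric manifold is contactomorphic to the standard sphere?}

\medskip

We answer it in the affirmative. One can take $\delta=0.95$ in all these dimensions, and pointwise pinching is enough (Theorem~\ref{thm:main}). With a larger constant, still independent of the dimension, we also treat arbitrary fundamental groups (Theorem~\ref{thm:spaceform}). We do not determine the optimal constants.

Our starting point is the method of Conti and Fern\'andez \cite{CF} for Einstein almost cok\"ahler manifolds. They use the Weitzenb\"ock formula to express the covariant derivatives of the structure forms through the curvature, and apply curvature identities on an associated almost K\"ahler manifold to show that the structure is close to being integrable. We follow this plan with the cone over $M$, as used in \cite{ADM:odd}, in place of their product $M\times S^1$. To avoid constants that grow with the dimension, we use Gray's identity \cite{Gray}, whose trace is the Weitzenb\"ock identity $\abs{\nabla\Omega}^2=s^*-s$. A dimension count shows that at each point some complex sectional curvature equals $1$ (Proposition~\ref{prop:plane}). This fixes the scale of the curvature, and pinching then bounds both the Nijenhuis tensor of the cone and the curvature of its canonical Hermitian connection (Proposition~\ref{prop:pinched}).

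The global argument adapts Ruh's proof of the differentiable sphere theorem \cite{Ruh}, in which an almost flat connection on $\R\oplus TM$ gives rise to a Gauss map. We use the Hermitian connection instead. The resulting map from the cone to $\C^{n+1}$ pulls back the standard symplectic form to a form taming the almost complex structure, and this identifies the contact structure (Proposition~\ref{prop:criterion}). The passage to quotients follows the averaging idea of Grove, Karcher and Ruh \cite{GKR}.

In Section~\ref{sec:examples} we give arbitrarily well pinched contact metric structures which are not Sasakian and whose almost CR structure is not integrable.

\section{Contact metric structures and their cones}\label{sec:prelim}
This section fixes notation and collects standard facts; a general reference is \cite{Blair}. All manifolds are connected. We write $\langle\cdot,\cdot\rangle$ for a metric and its complex bilinear extension, $\abs{\cdot}$ for the associated Hermitian norm, and $\norm{\cdot}$ for the \emph{operator} norm of a linear map. Our curvature conventions are
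\[R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]},\qquad R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle.\]

Let $(M,\alpha,g)$ be a contact metric manifold, with Reeb vector field $\xi$ and contact distribution $\mathcal H=\ker\alpha$. The equation $d\alpha(X,Y)=2g(\phi X,Y)$ defines an endomorphism $\phi$ which restricts to an orthogonal complex structure on $\mathcal H$. The \emph{cone} $\R_+\times M$ carries the almost K\"ahler structure
\[h=dr^2+r^2g,\qquad \Omega=\tfrac12d(r^2\alpha)=h(J\cdot,\cdot),\]
where $J(r\partial_r)=\xi$ and $J=\phi$ on $\mathcal H$. The structure is \emph{Sasakian} if the cone is K\"ahler.

We identify $M$ with $\{r=1\}$ and write $\nu=\partial_r$. Along $M$, the tangent bundle of the cone is a Hermitian vector bundle of rank $n+1$,
\[E=\R\nu\oplus TM.\]
The projection of $V\in E$ to $TM$ is denoted by $V'$. The Levi-Civita connection $D$ of the cone satisfies $D_V(r\partial_r)=V$ and $D_\nu J=0$. Its curvature tensor $\bar R$ vanishes when one argument is $\nu$, and for $X,Y,Z\in TM$
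\begin{equation}\label{eqn:cone}
\bar R(X,Y)Z=R(X,Y)Z-\bigl(\langle Y,Z\rangle X-\langle X,Z\rangle Y\bigr).
\end{equation}

The Nijenhuis tensor of $J$ is equivalent to the tensor
\[B(U,V,W)=(D_U\Omega)(V,W)=\langle (D_UJ)V,W\rangle.\]
Since $\Omega$ is closed, the cyclic sum of $B$ is zero, and
\begin{equation}\label{eqn:type}
D_{JV}J=-J\,D_VJ=(D_VJ)J.
\end{equation}
Thus $B$ has type $(3,0)+(0,3)$, and $D_\xi J=0$.

The \emph{canonical Hermitian connection} $\tD=D-\frac12J\,DJ$ preserves $h$ and $J$. Its curvature is
\begin{equation}\label{eqn:hermitian}
\tR(X,Y)=\tfrac12\bigl(\bar R(X,Y)-J\bar R(X,Y)J\bigr)-\tfrac14[D_XJ,D_YJ].
\end{equation}

Finally, the \emph{complex sectional curvature} of the plane spanned by independent vectors $Z,W\in T_xM\otimes\C$ is
\[K^\C(Z,W)=\frac{R(Z,W,\bar W,\bar Z)}{\abs{Z\wedge W}^2},\qquad \abs{Z\wedge W}^2=\abs Z^2\abs W^2-\abs{\langle Z,\bar W\rangle}^2.\]
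For real vectors this is the sectional curvature $K$. We denote by $k_-$ and $k_+$ the smallest and the largest sectional curvature at a given point, and set
\[\varepsilon=k_+-k_-,\qquad k_0=\tfrac12(k_++k_-).\]
The following estimates are classical (see \cite{Berger,Karcher} and \cite{Hernandez,YauZheng}).

\begin{lemma}\label{lemma:berger}
On a Riemannian manifold of dimension at least four, let $R_0$ be the difference between $R$ and the curvature tensor of constant curvature $k_0$. Then $\abs{R_0(X,Y,Z,W)}\leq\frac23\varepsilon$ for all real unit vectors $X,Y,Z,W$, and
\[k_--\tfrac13\varepsilon\leq K^\C\leq k_++\tfrac13\varepsilon.\]
\end{lemma}
\begin{proof}
The symmetric form $R_0(\cdot,Y,Y,\cdot)$ has norm at most $\frac12\varepsilon\abs Y^2$. By the Bianchi identity,
\begin{align*}
6R_0(X,Y,Z,W)={}&R_0(X,Y+Z,Y+Z,W)-R_0(X,Y-Z,Y-Z,W)\\
&-R_0(Y,X+Z,X+Z,W)+R_0(Y,X-Z,X-Z,W).
\end{align*}
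The parallelogram law bounds the right-hand side by $4\varepsilon$.

Any complex plane has a unitary basis $Z,W$ such that $\langle Z,W\rangle=0$ and $\langle Z,Z\rangle$, $\langle W,W\rangle$ are real. We can then write $Z=\cos a\,e_1+i\sin a\,e_2$ and $W=\cos b\,e_3+i\sin b\,e_4$, with $e_1,\dots,e_4$ orthonormal. By the Bianchi identity, $K^\C(Z,W)$ differs from a convex combination of the four curvatures $K(e_j,e_l)$, $j\leq2<l$, by $\pm\frac12\sin2a\sin2b\,R_0(e_1,e_2,e_3,e_4)$.
\end{proof}

\section{Pinched contact metric manifolds}\label{sec:local}
Throughout this section $(M,\alpha,g)$ is a contact metric manifold of dimension $2n+1\geq5$. All the statements are pointwise, and completeness plays no role.

We begin with Gray's identity \cite{Gray}, written on the cone. We include a proof, since the value of the constant matters.

\begin{lemma}\label{lemma:gray}
Let $\{e_k\}$ be a real orthonormal basis of $E_x$. If $Z,W\in E_x^{1,0}$ are linearly independent, then so are $Z',W'$, and
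\begin{equation}\label{eqn:gray}
\sum_k\abs{B(e_k,Z,W)}^2=4\bigl(1-K^\C(Z',W')\bigr)\abs{Z'\wedge W'}^2.
\end{equation}
\end{lemma}
\begin{proof}
The projection is injective on $E^{1,0}_x$, because its kernel is spanned by the real vector $\nu$.

Extend $Z,W$ to vector fields of type $(1,0)$ on the cone, and let $X,Y$ be vector fields of type $(0,1)$. Since $B$ vanishes on arguments of mixed type, $(D_XB)(Y,Z,W)=-B(D_XY,Z,W)$. The Ricci identity $D^2_{X,Y}J-D^2_{Y,X}J=[\bar R(X,Y),J]$ therefore gives
\[2i\bar R(X,Y,Z,W)=-B([X,Y]^{1,0},Z,W).\]
We have $(D_XJ)Y=-2i(D_XY)^{1,0}$. As the cyclic sum of $B$ is zero,
\[\langle[X,Y]^{1,0},e_k\rangle=\tfrac i2\bigl(B(X,Y,e_k)-B(Y,X,e_k)\bigr)=-\tfrac i2B(e_k,X,Y).\]
Hence $\bar R(X,Y,Z,W)=\frac14\sum_kB(e_k,X,Y)B(e_k,Z,W)$. Now take $X=\bar W$, $Y=\bar Z$ and use \eqref{eqn:cone}.
\end{proof}

Summing \eqref{eqn:gray} over a unitary basis gives the formula $\abs{D\Omega}^2=s^*-s$ for the scalar and $*$-scalar curvatures of the cone. The identity before summation carries more information, because its left-hand side must vanish on some plane. Dimension arguments of this kind go back to Olszak's work on almost K\"ahler manifolds of constant curvature \cite{Olszak:ak}.

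\begin{proposition}\label{prop:plane}
At each point $x\in M$ there is a complex plane in $T_xM\otimes\C$ with $K^\C=1$.
\end{proposition}
\begin{proof}
For $Z,W\in E_x^{1,0}$, the form $B(\cdot,Z,W)$ has type $(1,0)$ and vanishes on $\nu$ and $\xi$. So the linear map
\[Z\wedge W\mapsto B(\cdot,Z,W)\]
on $\Lambda^2E^{1,0}_x$ has complex rank at most $n$. The Grassmannian of planes in $E_x^{1,0}\cong\C^{n+1}$ is a subvariety of $\mathbb P(\Lambda^2E_x^{1,0})$ of dimension $2(n-1)\geq n$. It therefore meets every linear subspace of codimension at most $n$. Thus $B(\cdot,Z,W)=0$ for some independent $Z,W$, and Lemma~\ref{lemma:gray} applies.
\end{proof}

This fails in dimension three, where the flat torus is a contact metric manifold.

\begin{proposition}\label{prop:pointwise}
At each point of $M$,
\begin{equation}\label{eqn:scale}
k_-\leq1\leq k_++\tfrac13\varepsilon,
\end{equation}
and every unit vector $V\in E$ satisfies
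\begin{equation}\label{eqn:DJ}
\abs{(D_VJ)\nu}^2\leq1-k_-,\qquad \norm{D_VJ}^2\leq2\bigl(1-k_-+\tfrac13\varepsilon\bigr).
\end{equation}
\end{proposition}
\begin{proof}
Let $U_1,U_2\in E$ be unit vectors, and put $Z_j=\frac12(U_j-iJU_j)$ and $\beta=B(\cdot,Z_1,Z_2)$. Then $B(V,U_1,U_2)=2\operatorname{Re}\beta(V)$. Since $\beta(JV)=i\beta(V)$, we have $2\abs{\beta(V)}^2\leq\sum_k\abs{\beta(e_k)}^2$. If $Z_1,Z_2$ are dependent, then $\beta=0$. Otherwise, \eqref{eqn:gray} gives
\begin{equation}\label{eqn:real}
B(V,U_1,U_2)^2\leq8\bigl(1-K^\C(Z_1',Z_2')\bigr)\abs{Z_1'\wedge Z_2'}^2.
\end{equation}

Take first $U_1=\nu$ and $U_2=X\in\mathcal H$. Then $Z_1'=-\frac i2\xi$, so that $\abs{Z_1'\wedge Z_2'}^2=\frac18$ and
\[K^\C(Z_1',Z_2')=\tfrac12\bigl(K(\xi,X)+K(\xi,\phi X)\bigr)\geq k_-.\]
The vector $(D_VJ)\nu$ lies in $\mathcal H$, because $D_VJ$ and $JD_VJ$ are skew-symmetric. This proves the first inequality in \eqref{eqn:DJ}, and with it $k_-\leq1$.

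In general $\abs{Z_1'\wedge Z_2'}^2\leq\frac14$, so the second inequality in \eqref{eqn:DJ} follows from \eqref{eqn:real} and Lemma~\ref{lemma:berger}. The same lemma and Proposition~\ref{prop:plane} give $1\leq k_++\frac13\varepsilon$.
\end{proof}

In particular, the theorems of Blair \cite{Blair:flat} and Olszak \cite{Olszak} on constant curvature hold one point at a time:

\begin{corollary}
If all the sectional curvatures at a point $x\in M$ are equal, then they are equal to $1$, and $DJ$ vanishes at $x$.
\end{corollary}

Under a pinching assumption we obtain the estimates needed in the next section.

\begin{proposition}\label{prop:pinched}
Suppose that $g$ is pointwise $\delta$-pinched with $\frac{19}{20}\leq\delta<1$, and set
\[t_0=\frac{4(1-\delta)}{4-\delta}\leq\frac4{61}.\]
Then $1-t_0\leq K\leq1/\delta$ on all of $M$, and for $V\in E$ and $X,Y\in TM$,
\[\abs{(D_VJ)\nu}\leq\sqrt{t_0}\,\abs V,\qquad \Vert\tR(X,Y)\Vert\leq\tfrac{19}8t_0\abs{X\wedge Y}.\]
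\end{proposition}
\begin{proof}
Fix a point and put $t=1-k_-$. By \eqref{eqn:scale} and the pinching condition,
\[0\leq t\leq\tfrac43\varepsilon,\qquad \varepsilon\leq\frac{1-\delta}\delta(1-t).\]
Hence $t\leq t_0$, and $k_+\leq k_-/\delta\leq1/\delta$. The bound on $(D_VJ)\nu$ follows from \eqref{eqn:DJ}.

Let $X,Y$ be orthonormal. Since $1-k_0=t-\frac12\varepsilon$, Lemma~\ref{lemma:berger} and \eqref{eqn:cone} give $\norm{\bar R(X,Y)}\leq\frac23\varepsilon+\abs{t-\frac12\varepsilon}$. By \eqref{eqn:DJ}, the last term of \eqref{eqn:hermitian} has norm at most $t+\frac13\varepsilon$. Therefore
\[\Vert\tR(X,Y)\Vert\leq\varepsilon+t+\abs{t-\tfrac12\varepsilon}=\max\bigl\{\tfrac32\varepsilon,\ \tfrac12\varepsilon+2t\bigr\}.\]
The first entry is at most $\frac{3(1-\delta)}{2\delta}\leq\frac{19}8t_0$. The second is at most $\frac{1-\delta}{2\delta}(1-t)+2t$, which increases with $t$ and equals $\frac{19}8t_0$ at $t=t_0$.
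\end{proof}

\section{The complete case}\label{sec:complete}
In this section we prove the sphere theorem. We first show that a sufficiently parallel complex trivialization of $E$ determines the contact structure, and then construct such a trivialization.

Let $F\colon E\to\C^{n+1}$ be a Lipschitz map which is complex linear on each fibre. We regard $F$ as a section of $\operatorname{Hom}(E,\C^{n+1})$ and write $\tD_VF=\tD_{V'}F$ for $V\in E$. We call $F$ a \emph{$(\sigma,\theta)$-frame} if every unit vector $V\in E$ satisfies
\begin{equation}\label{eqn:frame}
\sigma\leq\abs{FV}\leq1,\qquad \Vert\tD_VF\Vert^2+\Vert\tD_{JV}F\Vert^2\leq\theta^2,
\end{equation}
the second condition being required over almost every point of $M$.

\begin{proposition}\label{prop:criterion}
Let $(M,\alpha,g)$ be a compact contact metric manifold on which $\abs{(D_VJ)\nu}\leq a\abs V$ for all $V\in E$. If there is a $(\sigma,\theta)$-frame $F$ with
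\[\theta+\tfrac12a<\sigma,\]
then $(M,\ker\alpha)$ is contactomorphic to the standard sphere. If a finite group $\Gamma$ of automorphisms of $(M,\alpha,g)$ also acts unitarily on $\C^{n+1}$ and $F$ is equivariant, then the contactomorphism can be chosen equivariant.
\end{proposition}
\begin{proof}
The second condition in \eqref{eqn:frame} is a bound on a continuous fibrewise norm of $\tD F$. So we can smooth $F$ by local convolutions and a partition of unity, changing the bounds in \eqref{eqn:frame} by arbitrarily small amounts. Averaging over $\Gamma$ restores equivariance, and multiplying by a constant close to $1$ restores $\norm F\leq1$. Hence we may assume that $F$ is smooth.

The map $f=F\nu\colon M\to\C^{n+1}$ has no zeros. Define
\[\Phi\colon\R_+\times M\to\C^{n+1},\qquad \Phi(r,x)=rf(x).\]
Since $\tD_V(r\partial_r)=V-\frac12J(D_VJ)\nu$ along $M$, we have
\[d\Phi(V)=FV-\tfrac12FJ(D_VJ)\nu+(\tD_VF)\nu,\qquad V\in E.\]
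Fix a unit vector $V$, and call these three terms $u$, $b$ and $w_1$. Put $w_2=-i(\tD_{JV}F)\nu$. By \eqref{eqn:type},
\[d\Phi(V)=u+b+w_1,\qquad d\Phi(JV)=i(u-b+w_2).\]
Let $\Omega_0=\langle i\,\cdot,\cdot\rangle$ be the standard symplectic form of $\C^{n+1}$. Then
\[\Phi^*\Omega_0(V,JV)=\abs{u+\tfrac12(w_1+w_2)}^2-\abs{b+\tfrac12(w_1-w_2)}^2.\]
This is positive, because $\abs u\geq\sigma$, $\abs b\leq\frac12a$ and
\[\tfrac12\abs{w_1+w_2}+\tfrac12\abs{w_1-w_2}\leq\bigl(\abs{w_1}^2+\abs{w_2}^2\bigr)^{1/2}\leq\theta.\]
Thus $\Phi^*\Omega_0$ tames $J$ along $M$, and by homogeneity on the whole cone.

In particular $\Phi$ is a local diffeomorphism. Since it maps rays to rays, $\psi=f/\abs f\colon M\to S^{2n+1}$ is also a local diffeomorphism. As $M$ is compact and the sphere is simply connected, $\psi$ is a diffeomorphism.

Let $\beta=\langle if,df\rangle$, and let $\alpha_0=\langle iz,dz\rangle$ be the standard contact form of the sphere. Then
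\[\Phi^*\Omega_0=\tfrac12d(r^2\beta),\qquad \psi^*\alpha_0=\abs f^{-2}\beta.\]
For $0\leq t\leq1$ put $\beta_t=(1-t)\alpha+t\beta$. The form $\frac12d(r^2\beta_t)$ is a convex combination of two forms taming $J$, so it is non-degenerate. Hence each $\beta_t$ is a contact form. By Gray's stability theorem \cite[Theorem 2.2.2]{Geiges}, an isotopy of $M$ carries $\ker\alpha$ to $\ker\beta$. Composing with $\psi$ gives the contactomorphism.

In the equivariant case, $\psi$ is equivariant and the forms $\beta_t$ are invariant. The isotopy is generated by the unique vector field $X_t\in\ker\beta_t$ for which $\iota_{X_t}d\beta_t+\dot\beta_t$ vanishes on $\ker\beta_t$. It therefore commutes with $\Gamma$.
\end{proof}

The construction of the frame uses three facts from comparison geometry (see \cite{Klingenberg,CheegerEbin}). Let $M$ be complete and simply connected, with $0<\lambda^2\leq K\leq\mu^2<4\lambda^2$.
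\begin{enumerate}
\item[(a)] The injectivity radius of $M$ is at least $\pi/\mu$ (Klingenberg).
\item[(b)] The three distances between any three points add up to at most $2\pi/\lambda$ (Toponogov).
\item[(c)] Let $Y$ be a normal Jacobi field with $Y(0)=0$ along a unit speed geodesic. On $(0,\pi/\mu)$, the ratio $\abs{Y(t)}/\sin\mu t$ is non-decreasing and the ratio $\abs{Y(t)}/\sin\lambda t$ is non-increasing (Rauch).
\end{enumerate}

We also need the usual estimate for the variation of parallel transport. Suppose that $\Vert\tR(X,Y)\Vert\leq\Lambda\abs{X\wedge Y}$. Let $t\mapsto c(s,t)$ be a smooth family of piecewise smooth paths from points $x(s)$ to a fixed point, and let $P(s)$ be $\tD$-parallel transport along them. Then
\begin{equation}\label{eqn:transport}
\Vert\tD_sP\Vert\leq\Lambda\int\abs{\partial_tc\wedge\partial_sc}\,dt.
\end{equation}
To see this, integrate $\tD_t\tD_sV=\tR(\partial_tc,\partial_sc)V$ for a section $V$ which is parallel along each path and constant at the fixed point.

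\begin{lemma}\label{lemma:frame}
Let $(M,\alpha,g)$ be a complete, simply connected contact metric manifold with $\frac{57}{61}\leq K\leq\frac{20}{19}$. Suppose that $\Vert\tR(X,Y)\Vert\leq\Lambda\abs{X\wedge Y}$, where $\Lambda\leq0.16$. Then there is a $(\sigma,\theta)$-frame with
\[\sigma=\cos(3.425\Lambda),\qquad\theta=1.12\Lambda+\frac\pi3\sin(3.425\Lambda).\]
\end{lemma}
\begin{proof}
By (a), the injectivity radius is at least $\pi\sqrt{19/20}>3$. In (b) and (c) we use the constants
\[\lambda=\frac{4\pi}{13},\qquad\mu=\frac\pi3.\]
They are admissible, since $\lambda^2<0.93441<\frac{57}{61}$ and $\mu^2>\frac{20}{19}$. Set
\[\sn(t)=\frac{\sin\lambda t}\lambda,\qquad \tau(\rho)=\int_0^\rho\frac{\sin\mu t}{\sin\mu\rho}\,dt=\frac1\mu\tan\frac{\mu\rho}2.\]
Choose points $p,q$ at distance $3$, and identify $E_p$ unitarily with $\C^{n+1}$. Let $\rho$ be the distance from $p$. By (b), the set $\{\rho\geq3\}$ lies within distance $\frac{13}2-6=\frac12$ of $q$.

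We define two unitary maps $E_x\to E_p$ by parallel transport. For $\rho(x)\leq3$, the map $F_1(x)$ is transport along the minimal geodesic to $p$. For $\rho(x)\geq3$, the map $F_2(x)$ is transport along the minimal geodesics from $x$ to $q$ and from $q$ to $p$. For $x=\exp_p(\rho v)$ with $\abs v=1$ and $0<\rho<3$, we define $F_2(x)$ by transporting radially outwards to $\hat x=\exp_p(3v)$ and then applying $F_2(\hat x)$.

We estimate their derivatives with \eqref{eqn:transport} and (c). On $\{\rho>3\}$, and in the directions tangent to $\{\rho=3\}$,
\begin{equation}\label{eqn:outside}
\Vert\tD_XF_2\Vert\leq\Lambda\tau(\tfrac12)\abs X.
\end{equation}
On $\{0<\rho<3\}$, both maps are parallel in the radial direction. Writing $X^\perp$ for the component of $X$ orthogonal to $\nabla\rho$, we find
\begin{equation}\label{eqn:inside}
\Vert\tD_XF_1\Vert\leq\Lambda\tau(\rho)\abs{X^\perp},\qquad
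\Vert\tD_XF_2\Vert\leq\Lambda\frac{I(\rho)}{\sn(\rho)}\abs{X^\perp},
\end{equation}
where
\[I(\rho)=\int_\rho^3\sn(t)\,dt+\tau(\tfrac12)\sn(3)=\frac{1+\cos\lambda\rho}{\lambda^2}+c_0\]
and
\[c_0=\frac{\tan(\pi/12)\sin(\pi/13)}{\lambda\mu}-\frac{1-\cos(\pi/13)}{\lambda^2}=0.0322\dots\]

The map $F_2F_1^{-1}$ at $\exp_p(\rho v)$ depends only on $v$. It is the holonomy $T(v)$ of the geodesic triangle with vertices $p,\hat x,q$, and it is the identity when $\hat x=q$. By \eqref{eqn:transport} and (c), the derivative of $T$ on the unit sphere of $T_pM$ has norm at most $\Lambda I(0)\leq2.18\Lambda$. This sphere has diameter $\pi$, and $2.18\pi<6.85$. So for every unit vector $V$, the angle between $F_1V$ and $F_2V$ is at most $6.85\Lambda$.

Now put $\chi(\rho)=\sin^2(\pi\rho/6)$ and define
\[F=(1-\chi)F_1+\chi F_2\quad\text{on }\{\rho\leq3\},\qquad F=F_2\quad\text{on }\{\rho\geq3\},\]
with $F(p)=\id$. This map is continuous, and the angle estimate gives $\sigma\leq\abs{FV}\leq1$ for unit $V$. The derivative bounds below show that it is Lipschitz.

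On $\{0<\rho<3\}$, the radial derivative of $F$ is $\chi'(\rho)(F_2-F_1)$. Since $\chi'\leq\pi/6$, its norm is at most
\[\theta_2=\frac\pi3\sin(3.425\Lambda).\]
For the other directions we use \eqref{eqn:inside}. First,
\[(1-\chi)\tau(\rho)=\frac{\sin\mu\rho}{2\mu}<0.48.\]
Next, put $y=\sin\lambda\rho$. By concavity of the sine, $\chi\leq(\frac{13}{12})^2\sin^2(\lambda\rho/2)$. Hence
\[\chi\frac{I(\rho)}{\sn(\rho)}=\frac\chi\lambda\cot\frac{\lambda\rho}2+c_0\lambda\frac\chi y\leq0.608\,y+0.032\,\frac\chi y.\]
If $\lambda\rho\leq\pi/2$, then $\chi\leq y$ and this is at most $0.64$. Otherwise $y$ lies in $[\sin\frac\pi{13},1]$, where the convex function $0.608y+0.032/y$ has maximum $0.64$. With $\theta_1=1.12\Lambda$, we conclude that
\[\Vert\tD_XF\Vert\leq\theta_1\abs{X^\perp}+\theta_2\abs{d\rho(X)}.\]

Let $V\in E$ be a unit vector, and let $z\in[0,1]$ be the length of the projection of $\nabla\rho$ to the plane spanned by $V$ and $JV$. The triangle inequality in $\R^2$ gives
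\[\bigl(\Vert\tD_VF\Vert^2+\Vert\tD_{JV}F\Vert^2\bigr)^{1/2}\leq\theta_1\sqrt{2-z^2}+\theta_2z.\]
Since $\theta_2\geq\theta_1$, the right-hand side is largest at $z=1$, where it equals $\theta$. On $\{\rho>3\}$, \eqref{eqn:outside} gives the smaller bound $\sqrt2\,\tau(\frac12)\Lambda\leq0.37\Lambda$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(M,\alpha,g)$ be a complete contact metric manifold of dimension $2n+1\geq5$. If $g$ is pointwise $0.95$-pinched, then the universal cover of $(M,\ker\alpha)$ is contactomorphic to $S^{2n+1}$ with its standard contact structure.
\end{theorem}
\begin{proof}
We may assume that $M$ is simply connected. Proposition~\ref{prop:pinched} applies with $t_0=\frac4{61}$. It gives $\frac{57}{61}\leq K\leq\frac{20}{19}$, so $M$ is compact by Myers' theorem. It also allows us to take $a=2/\sqrt{61}$ in Proposition~\ref{prop:criterion} and $\Lambda=\frac{19}{122}$ in Lemma~\ref{lemma:frame}. Since $3.425\Lambda<0.534$, we obtain
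\[\sigma>0.86,\qquad\theta<0.71,\qquad\tfrac12a<0.13.\]
Thus $\theta+\frac12a<\sigma$, and Proposition~\ref{prop:criterion} gives the result.
\end{proof}

Together with the three-dimensional theorem of \cite{EKM}, this yields a single statement for all dimensions:

\begin{corollary}
A compact, simply connected contact manifold of any dimension $2n+1\geq3$ admits a $0.95$-pinched compatible metric if and only if it is contactomorphic to the standard sphere.
\end{corollary}

To treat the fundamental group we use the following form of Kazhdan's theorem \cite{Kazhdan}. For each $\eta>0$ there is an $\eta'>0$, depending only on $\eta$, with this property: if $\Gamma$ is a finite group and $u\colon\Gamma\to\mathrm U(N)$ is a map with $\norm{u(\gamma_1\gamma_2)-u(\gamma_1)u(\gamma_2)}\leq\eta'$ for all $\gamma_1,\gamma_2$, then there is a homomorphism $\hat u\colon\Gamma\to\mathrm U(N)$ with $\norm{\hat u(\gamma)-u(\gamma)}\leq\eta$ for all $\gamma$.

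\begin{theorem}\label{thm:spaceform}
There is a constant $\delta_1<1$, independent of $n$, such that every complete, pointwise $\delta_1$-pinched contact metric manifold of dimension $2n+1\geq5$ is contactomorphic to the quotient of the standard sphere by a finite subgroup of $\mathrm U(n+1)$ acting freely.
\end{theorem}
\begin{proof}
Write the manifold as $M/\Gamma$ with $M$ simply connected, and suppose that it is pointwise $\delta$-pinched with $0.95\leq\delta<1$. Then $M$ is compact, of diameter at most $\frac{13}4$, and $\Gamma$ is finite. Proposition~\ref{prop:pinched} and Lemma~\ref{lemma:frame} provide a constant $a$ and a $(\sigma,\theta)$-frame $F$. The numbers $a$, $\theta$ and $1-\sigma$ depend only on $\delta$ and tend to zero as $\delta\to1$. By construction, $F$ is unitary at some point $p$.

For $\gamma\in\Gamma$, the map $F^\gamma=F\circ\gamma_*$ is again a $(\sigma,\theta)$-frame. The matrix-valued function $F^\gamma F^*$ is Lipschitz with constant $2\theta$. Its value at $p$ is within $1-\sigma$ of a unitary matrix $u(\gamma)$. Since $\norm{\id-F^*F}\leq1-\sigma^2$, at every point
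\[\norm{F^\gamma-u(\gamma)F}\leq\kappa,\qquad \kappa=\tfrac{13}2\theta+(1-\sigma)+(1-\sigma^2).\]
Using $F^{\gamma_1\gamma_2}=(F^{\gamma_1})^{\gamma_2}$ and evaluating at $p$, we get
\[\norm{u(\gamma_1\gamma_2)-u(\gamma_1)u(\gamma_2)}\leq3\kappa.\]
If $\delta$ is close enough to $1$, Kazhdan's theorem gives a homomorphism $\hat u$ within $\frac14$ of $u$. The average
\[\hat F=\frac1{\abs\Gamma}\sum_{\gamma\in\Gamma}\hat u(\gamma)^{-1}F^\gamma\]
satisfies $\hat F\circ\gamma_*=\hat u(\gamma)\hat F$ and $\Vert\hat F-F\Vert\leq\kappa+\frac14$. The upper bounds in \eqref{eqn:frame} are preserved by averaging, so $\hat F$ is an equivariant $(\sigma-\kappa-\frac14,\theta)$-frame.

For $\delta$ close to $1$ we have $\theta+\frac12a<\sigma-\kappa-\frac14$. None of the conditions imposed on $\delta$ involves $n$ or $\Gamma$. Proposition~\ref{prop:criterion} now gives a contactomorphism $M\to S^{2n+1}$ which conjugates the free action of $\Gamma$ to the linear action $\hat u$.
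\end{proof}

\section{Pinched contact metric manifolds which are not Sasakian}\label{sec:examples}
Constant curvature forces a contact metric manifold of dimension at least five to be Sasakian. In this section we check that no pinching constant $\delta<1$ does so, even if the Sasakian condition is weakened to one of its two halves.

\begin{proposition}\label{prop:example}
For every $n\geq2$ and $\delta<1$, the standard contact form on $S^{2n+1}$ has a $\delta$-pinched compatible metric for which the Reeb vector field is not Killing and the almost CR structure is not integrable.
\end{proposition}
\begin{proof}
Start from the round structure. Near a point $p$, choose an orthonormal frame $e_1,\phi e_1,\dots,e_n,\phi e_n$ of $\mathcal H$. Let $w$ be a smooth function supported in the domain of this frame, with $w(p)=0$ and $dw_p=\alpha+\langle e_2,\cdot\rangle$.

Define $g_t$ by declaring the vectors
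\[e^{-tw/2}e_1,\quad e^{tw/2}\phi e_1,\quad e_2,\quad\phi e_2,\quad\dots,\quad e_n,\quad\phi e_n,\quad\xi\]
to be orthonormal. This change of frame preserves $d\alpha$, so $g_t$ is compatible. As $t\to0$, the metrics $g_t$ converge smoothly to the round metric. They are therefore $\delta$-pinched for small $t$.

Let $t\neq0$. At $p$ we have $(\mathcal L_\xi g_t)(e_1,e_1)=t$, so $\xi$ is not Killing. Put $Z_j=e_j-i\phi e_j$. The vector fields $Z_2$ and $Z_1^t=e_1-ie^{tw}\phi e_1$ have type $(1,0)$ for the new structure, which agrees with the old one at $p$. At that point,
\[[Z_2,Z_1^t]=[Z_2,Z_1]-it\,\phi e_1.\]
The first term has type $(1,0)$ and the second does not. Hence the almost CR structure is not integrable.
\end{proof}

\begin{remark}
Pinching of the Ricci curvature is not sufficient in Theorem~\ref{thm:main}. For $n\geq2$, the Stiefel manifold $\mathrm{SO}(n+2)/\mathrm{SO}(n)$ is simply connected and carries a Sasaki--Einstein metric \cite{BG}, but it is not a sphere.
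\end{remark}

\begin{remark}
The value $0.95$ comes from the estimates in Proposition~\ref{prop:pinched} and Lemma~\ref{lemma:frame}, which leave some room. We do not know whether Theorem~\ref{thm:main} holds for every $\delta>\frac14$, as the differentiable sphere theorem \cite{BS} does.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ADM:odd} V. Apostolov, T. Dr\u{a}ghici, A. Moroianu, The odd-dimensional Goldberg conjecture, \emph{Math. Nachr.} \textbf{279} (2006), 948--952.

\bibitem{Berger} M. Berger, Sur quelques vari\'et\'es riemanniennes suffisamment pinc\'ees, \emph{Bull. Soc. Math. France} \textbf{88} (1960), 57--71.

\bibitem{Blair:flat} D. E. Blair, On the non-existence of flat contact metric structures, \emph{T\^ohoku Math. J.} \textbf{28} (1976), 373--379.

\bibitem{Blair} D. E. Blair, \emph{Riemannian Geometry of Contact and Symplectic Manifolds}, 2nd ed., Progr. Math. 203, Birkh\"auser, 2010.

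\bibitem{BG} C. P. Boyer, K. Galicki, \emph{Sasakian Geometry}, Oxford University Press, 2008.

\bibitem{BS} S. Brendle, R. Schoen, Manifolds with $1/4$-pinched curvature are space forms, \emph{J. Amer. Math. Soc.} \textbf{22} (2009), 287--307.

\bibitem{CheegerEbin} J. Cheeger, D. G. Ebin, \emph{Comparison Theorems in Riemannian Geometry}, North-Holland, 1975.

\bibitem{CF} D. Conti, M. Fern\'andez, Einstein almost cok\"ahler manifolds, \emph{Math. Nachr.} \textbf{289} (2016), 1396--1407.

\bibitem{Eliashberg} Y. Eliashberg, Contact $3$-manifolds twenty years since J. Martinet's work, \emph{Ann. Inst. Fourier} \textbf{42} (1992), 165--192.

\bibitem{EKM} J. B. Etnyre, R. Komendarczyk, P. Massot, Tightness in contact metric $3$-manifolds, \emph{Invent. Math.} \textbf{188} (2012), 621--657.

\bibitem{EKM2} J. B. Etnyre, R. Komendarczyk, P. Massot, Quantitative Darboux theorems in contact geometry, \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016), 7845--7881.

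\bibitem{GeHuang} J. Ge, Y. Huang, $1/4$-pinched contact sphere theorem, \emph{Asian J. Math.} \textbf{20} (2016), 893--902.

\bibitem{Geiges} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge University Press, 2008.

\bibitem{Gray} A. Gray, Curvature identities for Hermitian and almost Hermitian manifolds, \emph{T\^ohoku Math. J.} \textbf{28} (1976), 601--612.

\bibitem{GKR} K. Grove, H. Karcher, E. A. Ruh, Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems, \emph{Math. Ann.} \textbf{211} (1974), 7--21.

\bibitem{HeSun} W. He, S. Sun, Frankel conjecture and Sasaki geometry, \emph{Adv. Math.} \textbf{291} (2016), 912--960.

\bibitem{Hernandez} L. Hern\'andez, K\"ahler manifolds and $1/4$-pinching, \emph{Duke Math. J.} \textbf{62} (1991), 601--611.

\bibitem{Karcher} H. Karcher, A short proof of Berger's curvature tensor estimates, \emph{Proc. Amer. Math. Soc.} \textbf{26} (1970), 642--644.

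\bibitem{Kazhdan} D. Kazhdan, On $\varepsilon$-representations, \emph{Israel J. Math.} \textbf{43} (1982), 315--323.

\bibitem{Klingenberg} W. Klingenberg, \"Uber Riemannsche Mannigfaltigkeiten mit positiver Kr\"ummung, \emph{Comment. Math. Helv.} \textbf{35} (1961), 47--54.

\bibitem{Olszak:ak} Z. Olszak, A note on almost Kaehler manifolds, \emph{Bull. Acad. Polon. Sci.} \textbf{26} (1978), 139--141.

\bibitem{Olszak} Z. Olszak, On contact metric manifolds, \emph{T\^ohoku Math. J.} \textbf{31} (1979), 247--253.

\bibitem{Ruh} E. A. Ruh, Curvature and differentiable structures on spheres, \emph{Comment. Math. Helv.} \textbf{46} (1971), 127--136.

\bibitem{Ustilovsky} I. Ustilovsky, Infinitely many contact structures on $S^{4m+1}$, \emph{Internat. Math. Res. Notices} (1999), no. 14, 781--791.

\bibitem{YauZheng} S.-T. Yau, F. Zheng, Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold, \emph{Invent. Math.} \textbf{103} (1991), 527--535.

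\end{thebibliography}

\end{document}
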